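\documentclass{amsart}
\usepackage{amssymb,mathtools,enumerate,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\DB}{\underline{\Omega}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\cdh}{\mathrm{cdh}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
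\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rank}{rank}

\title{$K$-regularity and multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a form of Vorst's conjecture whose bound does not involve the dimension. If an affine complex variety is $K_m$-regular and $m\geq 4\log_2e+15$, then it is smooth at every point of multiplicity at most $e$. Likewise, $K_{3c+6}$-regularity implies smoothness at every point of embedding codimension at most $c$. No assumption is made on the type of the singularities. Both results come from a new constraint that $K$-regularity places on the symmetric powers of the conormal module.
\end{abstract}
\maketitle

\section{Introduction}

A scheme $X$ is \emph{$K_m$-regular} if the pullback maps
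\[
K_m(X)\longrightarrow K_m(X\times\mathbb A^r)
\]
are bijective for all $r\geq0$. The condition becomes stronger as $m$ grows \cite{Vorst}, and regular noetherian schemes satisfy it for every $m$ \cite{Quillen}. Vorst \cite{Vorst} conjectured a converse: a $K_{d+1}$-regular affine variety of dimension $d$ is regular. This is a theorem of Corti\~nas--Haesemeyer--Weibel \cite{CHW} in characteristic zero, and of Kerz--Strunk--Tamme \cite{KST} over perfect fields of positive characteristic.

Does the dimension really belong in this statement? Recent results in characteristic zero suggest that it does not. Haesemeyer--Weibel \cite{HW} showed that $K_2$-regular affine varieties are normal, and they roughly halved Vorst's bound for local complete intersections (lci). Shen \cite{Shen} then showed that $K_2$-regularity suffices for lci varieties of any dimension. Haesemeyer and Henderson-Walshe \cite{HH} did the same for toric varieties, and Satriano--Shen \cite{SS} showed that $K_1$-regularity suffices for finite quotient singularities. Each of the last three results depends on the special structure of the singularities in question.

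Here we give bounds that are independent of the dimension and apply to arbitrary singularities. The first replaces the dimension by the logarithm of the multiplicity.

\begin{theorem}\label{thm:mult}
Let $X$ be an affine complex variety and let $x\in X$ be a point of multiplicity $e$. If $X$ is $K_m$-regular for some
\[
m\geq 4\log_2e+15,
\]
then $X$ is smooth at $x$.
\end{theorem}

For example, $K_{55}$ detects every singular point of multiplicity at most $1000$, in every dimension. The second bound involves only the embedding codimension $\dim T_xX-\dim_xX$, and it allows the multiplicity to be arbitrarily large.

\begin{theorem}\label{thm:codim}
Let $X$ be an affine complex variety and let $x\in X$ be a point of embedding codimension $c$. If $X$ is $K_{3c+6}$-regular, then $X$ is smooth at $x$. In particular, for $X\subset\mathbb A^N$ closed of pure codimension $c$,
\[
X\text{ is $K_{3c+6}$-regular}\quad\Longleftrightarrow\quad X\text{ is smooth}.
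\]
\end{theorem}

\begin{remark}
Both theorems extend to varieties whose singular locus lies in an affine closed subvariety. For these, the spectral sequence argument of \cite[\S4]{SS} shows that $K_m$-regularity passes to affine open subsets. Some hypothesis of this kind is needed, by \cite[Theorem 1.2]{SS}.
\end{remark}

The strongest statement one could hope for is an affirmative answer to the following.

\begin{question}\label{q:K2}
Is every $K_2$-regular affine complex variety smooth? Is this at least true with $2$ replaced by some absolute constant?
\end{question}

We do not settle Question \ref{q:K2}, and we do not expect our constants to be optimal. Our theorems give a positive answer to its second part for varieties of bounded multiplicity or bounded codimension. They also show that the multiplicity of a singular $K_m$-regular point would have to grow exponentially with $m$.

\medskip

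Rather than studying the sheaves $\Omega^p_X$, whose ranks depend on $\dim X$, we work with the symmetric powers of the conormal module, whose ranks depend only on the codimension. Theorems \ref{thm:mult} and \ref{thm:codim} are deduced from the following result.

\begin{theorem}\label{thm:conormal}
Let $X$ be a $K_m$-regular affine complex variety with $m\geq2$, and let $R$ be its local ring at a generic point of $\Sing(X)$. Write $R=A/I$, where $(A,\fn,\kappa)$ is a regular local ring essentially of finite type over $\CC$ and $I\subset\fn^2$. Let $c$ be the height of $I$, let $F$ be the minimal free complex representing the shifted cotangent complex $L_{R/A}[-1]$, and put $N_k=\Sym^k_R(I/I^2)$.
\begin{enumerate}
\item\label{acyclic} We have $H_i(\Sym^k_RF)=0$ whenever $i\geq1$ and $2k+i<m$.
\item\label{factor} Let $k\geq0$ and $2k+2<m$. There are a perfect complex $M_k$ of $A$-modules, whose homology is killed by $I$, and a morphism $u_k\colon N_k\to M_k$ in $D(A)$ with the following properties. First,
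\[
\Tor^A_j(M_k,\kappa)=0\quad\text{for }j>c.
\]
Second, for all $a\in\fn$ and $f\in I$, the multiplication maps
\[
a\colon N_k\to N_k\qquad\text{and}\qquad f\colon N_k\to N_{k+1}
\]
factor through $u_k$.
\end{enumerate}
\end{theorem}

Part (\ref{factor}) lets us treat $N_k$ as though it were a maximal Cohen--Macaulay module, even when $R$ is not Cohen--Macaulay. Part (\ref{acyclic}), together with Shen's theorem in the lci case, forces $I$ to have many generators and syzygies. These two facts conflict once $m$ is large compared with $\log e$ or with $c$.

Several ingredients have precedents. For $k=0$, the factorization of multiplication by $a$ is in the spirit of Tomari's theorem that isolated Du Bois singularities are quasi-Buchsbaum; see \cite[Proposition A.1]{KS} and \cite{BMS}. The use of complexes on a resolution as substitutes for Cohen--Macaulay modules goes back to Roberts \cite{Roberts}. Musta\c{t}\u{a}--Popa \cite{MP} relate the Du Bois complexes to the Hodge filtration on local cohomology and, in the lci case, to powers of the conormal bundle. The complexes in \S\ref{sec:conormal} are modeled on the duals of the graded pieces of that filtration. Finally, when $A/I$ and $A/I^2$ are Cohen--Macaulay, a length count like ours appears in work of Mantero--Xie \cite[Proposition 5.1]{MX}.

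The inequality behind Theorem \ref{thm:mult} (Theorem \ref{thm:inequality}) also takes the codimension into account. As a result, it gives uniform bounds in families where the dimension, codimension and multiplicity are all unbounded.

\begin{corollary}\label{cor:reduction}
Let $x$ be an isolated singular point of an affine complex variety $X$, and let $\fm\subset\cO_{X,x}$ be the maximal ideal. If $\fm^{t+1}=\fq\fm^t$ for some parameter ideal $\fq$ and some $t\geq 1$, then $X$ is not $K_{30t+1}$-regular.
\end{corollary}

The case $t=1$ covers all isolated Cohen--Macaulay singularities of minimal multiplicity.

\section{Background}

A variety is a reduced separated scheme of finite type over $\CC$. Differentials are taken over $\CC$ unless another base is shown. Lower indices on complexes are homological and upper indices are cohomological. We write $\ell(-)$ for length and $\mu(-)$ for the minimal number of generators.

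\subsection{Differential forms and resolutions}\label{subsec:forms}

Let $\DB^p_X$ be the $p$-th Du Bois complex of $X$. It is the derived pushforward to the Zariski site of the cdh sheafification of $\Omega^p$ \cite[Lemma 2.1]{Shen}. It has no cohomology in negative degrees, and it equals $\Omega^p_X$ when $X$ is smooth.

Let $X$ be irreducible of dimension $n$ and put $Z=\Sing(X)$. Choose a resolution $\pi\colon\tX\to X$ that is an isomorphism over $X\setminus Z$ and for which $E=\pi^{-1}(Z)_{\mathrm{red}}$ is a simple normal crossing divisor. We use three standard facts.
\begin{enumerate}[(a)]
\item For any complex of cdh sheaves $\cK$, pullback identifies the fiber of $R\Gamma_{\cdh}(X,\cK)\to R\Gamma_{\cdh}(Z,\cK)$ with the fiber of $R\Gamma_{\cdh}(\tX,\cK)\to R\Gamma_{\cdh}(E,\cK)$.
\item Restriction induces an isomorphism $\Omega^p_{\tX}/\Omega^p_{\tX}(\log E)(-E)\simeq\DB^p_E$; see \cite[\S7.3]{PS}.
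\item (Steenbrink vanishing \cite[Theorem 2]{Steenbrink}.) We have $R^q\pi_*\Omega^p_{\tX}(\log E)(-E)=0$ for $p+q>n$.
\end{enumerate}

\subsection{$K$-regularity}

Let $L^p_X$ be the $p$-th derived exterior power of the cotangent complex, and let $C^p_X$ be the cone of the composite $L^p_X\to\Omega^p_X\to\DB^p_X$. Define $C^p_{X/\QQ}$ in the same way using differentials over $\QQ$. For affine $X$, the computation of Bass' $NK$-groups in \cite{CHWW}, as restated in \cite[Theorem 2.8 and Remark 2.9]{Shen}, says that
\begin{equation}\label{eq:criterion}
X\text{ is $K_m$-regular}\quad\Longleftrightarrow\quad \cH^j(C^p_{X/\QQ})=0\ \text{ whenever }j\geq p-m.
\end{equation}
In particular, affine open subsets of a $K_m$-regular affine variety are $K_m$-regular.

\begin{lemma}\label{lem:overC}
If $X$ is affine and $K_m$-regular, then $\cH^j(C^p_X)=0$ whenever $j\geq p-m$.
\end{lemma}

\begin{proof}
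Filter forms over $\QQ$ by the number of factors coming from $\Omega^1_{\CC/\QQ}$. This induces compatible filtrations on $L^p_{X/\QQ}$ and $\DB^p_{X/\QQ}$; see \cite[Lemmas 4.1 and 4.2]{CHW} and \cite[\S2.5]{Shen}. We obtain an exact triangle $D\to C^p_{X/\QQ}\to C^p_X$ in which $D$ is an iterated extension of the complexes $\Omega^i_{\CC/\QQ}\otimes_\CC C^{p-i}_X$ for $1\leq i\leq p$. By induction on $p$, we have $\cH^j(D)=0$ for $j\geq p-m$. The lemma now follows from \eqref{eq:criterion} and the long exact sequence.
\end{proof}

\begin{theorem}\label{thm:known}
Let $X$ be a $K_2$-regular affine complex variety.
\begin{enumerate}
\item\label{normal} \textup{(Haesemeyer--Weibel \cite[Theorem 0.1]{HW})} $X$ is normal.
\item\label{lci} \textup{(Shen \cite{Shen})} If $X$ is a local complete intersection, then $X$ is smooth.
\end{enumerate}
\end{theorem}

\subsection{The conormal module}\label{subsec:conormal}

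For a complex $G$ of modules over a $\QQ$-algebra, $\Sym G=\bigoplus_k\Sym^kG$ denotes the free graded-commutative dg algebra on $G$. It is symmetric on the even part of $G$ and exterior on the odd part. Since $\Sym^kG$ is the image of the symmetrizing idempotent on $G^{\otimes k}$, the functor $\Sym^k$ preserves quasi-isomorphisms between bounded above complexes of projective modules.

Let $R=A/I$, where $(A,\fn,\kappa)$ is a regular local $\QQ$-algebra. The complex $L_{R/A}[-1]$ has finitely generated homology, concentrated in homological degrees $\geq0$, and its $H_0$ is $I/I^2$. It is therefore represented by a complex of finite free $R$-modules
\[
F=[\ \cdots\to F_2\to F_1\to F_0\ ],\qquad \partial F\subset\fn F.
\]
We have $\rank F_0=\mu(I)$, and $H_0(\Sym F)=\Sym_R(I/I^2)$ as graded rings. If $I$ is prime of height $c$, then $I/I^2$ has rank $c$, so $\Sym^k(I/I^2)$ has rank $\binom{c+k-1}{k}$.

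\begin{theorem}[Briggs {\cite{Briggs}}]\label{thm:Briggs}
If $I/I^2$ has finite projective dimension over $R$, then $I$ is generated by a regular sequence.
\end{theorem}

We need only the older case of projective dimension at most one, which goes back to Gulliksen and Vasconcelos.

\section{Symmetric powers of the conormal module: proof of Theorem \ref{thm:conormal}}\label{sec:conormal}

The proof has two steps. We first assemble the Du Bois complexes into a complex that computes $N_k$. We then compare this complex with its logarithmic analogue on a resolution.

We may replace $X$ by any affine neighborhood of the chosen generic point of $\Sing(X)$. By Theorem \ref{thm:known}(\ref{normal}), $R$ is a domain. After spreading out the presentation $R=A/I$ and shrinking, we may assume the following:
\begin{itemize}
\item $X=\Spec S$ with $S=B/J$, where $B$ is a smooth $\CC$-domain and $J$ is a prime of height $c$;
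\item $Z=\Sing(X)$ is defined by a prime $\fp\subset B$, and $J\subset\fp^2$;
\item $A=B_\fp$ and $I=JA$.
\end{itemize}
Put $W=\Omega^1_B$, a finite projective $B$-module, and $P_k=\Sym^k_S(J/J^2)$. Thus $N_k=(P_k)_\fp$.

\subsection{Comparison with cdh cohomology}

For a $B$-scheme $T$ of finite type, let $\cK_T$ be the sheaf of dg algebras $\Sym_B(W)\otimes_B\Omega^\bullet_T$ with the $\cO_T$-linear differential
\begin{equation}\label{eq:differential}
w_1\cdots w_j\otimes\omega\longmapsto\sum_i w_1\cdots\widehat{w_i}\cdots w_j\otimes(w_i|_T\wedge\omega).
\end{equation}
It is the direct sum over $k\geq 0$ of the complexes
\[
\cK^k_T=\big[\Sym^kW\otimes_B\cO_T\to\Sym^{k-1}W\otimes_B\Omega^1_T\to\cdots\to\Omega^k_T\big],
\]
placed in cohomological degrees $0,\dots,k$. These are functorial in $T$, so we may sheafify them in the cdh topology and set
\[
U_k=R\Gamma_{\cdh}(X,\cK^k)\in D(B).
\]
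The filtration by form degree shows that $U_k$ is an iterated extension of the complexes
\begin{equation}\label{eq:pieces}
\Sym^{k-p}W\otimes_BR\Gamma(X,\DB^p_X)[-p],\qquad 0\leq p\leq k.
\end{equation}
In particular $H^j(U_k)=0$ for $j<0$. Lemma \ref{lem:overC} gives $\DB^0_X=\cO_X$, so we also have an inclusion
\begin{equation}\label{eq:inclusion}
H^0(U_k)\subset\Sym^kW\otimes_BS.
\end{equation}

\begin{proposition}\label{prop:comparison}
We have $H_i(\Sym^k_RF)=0$ whenever $i\geq1$ and $2k+i<m$. If $2k<m$, there is an isomorphism $P_k\simeq U_k$ in $D(B)$ whose composite with \eqref{eq:inclusion} sends $f_1\cdots f_k$ to $df_1\cdots df_k$ for all $f_1,\dots,f_k\in J$.
\end{proposition}

\begin{proof}
Represent $L_{S/\CC}$ by a complex $Q$ of free $S$-modules in cohomological degrees $\leq0$. Lift the map $W\otimes_BS\to\Omega^1_S=H^0(Q)$ to a map $W\otimes_BS\to Q$, and let
\[
G=(W\otimes_BS)\oplus Q[-1]
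\]
be its mapping fiber. By the transitivity triangle, $G$ represents $L_{S/B}[-1]$. We identify $H^0(G)$ with $J/J^2$ in such a way that the projection to $W\otimes_BS$ is $f\mapsto df$. It follows that $\Sym^kG$ has no cohomology in positive degrees, that $H^0(\Sym^kG)=P_k$, and that $(\Sym^kG)_\fp\simeq\Sym^k_RF$.

The augmentation $Q\to\Omega^1_S$ gives a map $G\to\Gamma(X,\cK^1_X)$, which extends to a map of dg algebras $\Sym G\to\Gamma(X,\cK_X)$. We thus obtain
\[
\gamma_k\colon\Sym^kG\longrightarrow\Gamma(X,\cK^k_X)\longrightarrow U_k.
\]
Filter $\Sym^kG$ by the number $p$ of factors from $Q[-1]$. The graded pieces are $\Sym^{k-p}W\otimes_B(\bigwedge^pQ)[-p]$. The map $\gamma_k$ is filtered, and on graded pieces it is induced by the comparison maps $L^p_X\to\DB^p_X$. Hence $\Cone(\gamma_k)$ is an iterated extension of the complexes
\[
\Sym^{k-p}W\otimes_BR\Gamma(X,C^p_X)[-p],\qquad0\leq p\leq k.
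\]
By Lemma \ref{lem:overC}, the $p$-th of these has no cohomology in degrees $\geq2p-m$. Therefore $H^j(\gamma_k)$ is an isomorphism for every $j>2k-m$.

If $i\geq1$ and $2k+i<m$, this gives $H^{-i}(\Sym^kG)=H^{-i}(U_k)=0$, which is the first assertion. If $2k<m$, it gives $H^0(U_k)=P_k$ and $H^j(U_k)=0$ for $j>0$. The formula for the image of $f_1\cdots f_k$ holds because $\Sym G\to\Gamma(X,\cK_X)$ is multiplicative.
\end{proof}

\subsection{Logarithmic complexes}

Let $\pi\colon\tX\to X$ and $E$ be as in \S\ref{subsec:forms}. Formula \eqref{eq:differential} also defines a differential on
\[
\cM=\bigoplus_k\cM^k=\Sym_B(W)\otimes_B\Omega^\bullet_{\tX}(\log E),
\]
where $\cM^k$ has $\Sym^{k-p}W\otimes_B\Omega^p_{\tX}(\log E)$ in degree $p$. Since the differential is $\cO_{\tX}$-linear, $\cM(-E)$ is a dg ideal of $\cM$, and
\[
\cM(-E)\subset\cK_{\tX}\subset\cM.
\]

\begin{lemma}\label{lem:CM}
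We have $\Ext^j_B(R\Gamma(\tX,\cM^k),B)=0$ for all $j>c$ and all $k\geq0$.
\end{lemma}

\begin{proof}
The module $W$ is projective and $\omega_B$ is invertible. Filtering by form degree, it therefore suffices to treat $R\Gamma(\tX,\Omega^p_{\tX}(\log E))[-p]$, with $\omega_B$ in place of $B$. Put $n=\dim X$, so that $\dim B=n+c$. Grothendieck duality for the proper map $\tX\to\Spec B$ gives
\[
\Ext^j_B\big(R\Gamma(\tX,\Omega^p_{\tX}(\log E))[-p],\,\omega_B\big)\simeq H^{j+p-c}\big(\tX,\Omega^{n-p}_{\tX}(\log E)(-E)\big).
\]
If $j>c$, then $(j+p-c)+(n-p)>n$. As $X$ is affine, the right side is then zero by Steenbrink vanishing.
\end{proof}

Pullback to $\tX$ and the inclusion $\cK^k_{\tX}\subset\cM^k$ define a morphism
\[
\alpha_k\colon U_k\longrightarrow R\Gamma_{\cdh}(\tX,\cK^k)=R\Gamma(\tX,\cK^k_{\tX})\longrightarrow R\Gamma(\tX,\cM^k).
\]

\begin{lemma}\label{lem:back}
There is a morphism $\beta_k\colon R\Gamma(\tX,\cM^k(-E))\to U_k$ in $D(B)$ such that $\alpha_k\beta_k$ is induced by the inclusion $\cM^k(-E)\subset\cM^k$.
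\end{lemma}

\begin{proof}
Applying fact (b) of \S\ref{subsec:forms} term by term gives $R\Gamma_{\cdh}(E,\cK^k)=R\Gamma(\tX,\cK^k_{\tX}/\cM^k(-E))$. So $R\Gamma(\tX,\cM^k(-E))$ is the fiber of $R\Gamma_{\cdh}(\tX,\cK^k)\to R\Gamma_{\cdh}(E,\cK^k)$. By fact (a), pullback identifies it with the fiber of $U_k\to R\Gamma_{\cdh}(Z,\cK^k)$. Take $\beta_k$ to be the canonical map from this fiber to $U_k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:conormal}}

\begin{proof}[Proof of Theorem \ref{thm:conormal}]
Part (\ref{acyclic}) is contained in Proposition \ref{prop:comparison}. For (\ref{factor}), let $2k+2<m$, and use that proposition to identify $U_k$ with $P_k$ and $U_{k+1}$ with $P_{k+1}$. For $j\in\{k,k+1\}$, the map
\[
H^0(\alpha_j)\colon P_j\longrightarrow H^0(R\Gamma(\tX,\cM^j))\subset\Sym^jW\otimes_B\Gamma(\tX,\cO_{\tX})
\]
sends $f_1\cdots f_j$ to $df_1\cdots df_j$. It is injective by \eqref{eq:inclusion}.

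Let $f\in J$. Since $J\subset\fp^2$, we have $df\in\fp W$, and the elements of $\fp$ vanish on $E$. Thus $df\otimes1$ is a section of degree zero of $\cM^1(-E)$. It is a cocycle because $f$ pulls back to zero on $\tX$. We may therefore form the composite
\[
\phi\colon P_k\xrightarrow{\ \alpha_k\ }R\Gamma(\tX,\cM^k)\xrightarrow{\ df\otimes1\ }R\Gamma(\tX,\cM^{k+1}(-E))\xrightarrow{\ \beta_{k+1}\ }P_{k+1}.
\]
Being a morphism in $D(B)$ between modules, $\phi$ is a module homomorphism. For $v\in P_k$, Lemma \ref{lem:back} gives
\[
\alpha_{k+1}(\phi(v))=df\cdot\alpha_k(v)=\alpha_{k+1}(fv).
\]
By injectivity, $\phi(v)=fv$. So $f\colon P_k\to P_{k+1}$ factors through $\alpha_k$.

An element $a\in\fp$ is a section of $\cM^0(-E)=\cO_{\tX}(-E)$. The same argument shows that $\beta_k\circ a\circ\alpha_k$ is multiplication by $a$ on $P_k$.

Finally, let $M_k=R\Gamma(\tX,\cM^k)_\fp$ and $u_k=(\alpha_k)_\fp$. The homology of $M_k$ is bounded and finitely generated over $R$, so $M_k$ is perfect over the regular ring $A$. If $j$ is the top homological degree of its minimal free resolution, then $\Ext^j_A(M_k,A)\neq0$ by Nakayama's lemma. Hence $j\leq c$ by Lemma \ref{lem:CM}, which is the required vanishing of $\Tor$.
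\end{proof}

\section{$K$-regularity and multiplicity: proof of Theorem \ref{thm:mult}}\label{sec:mult}

Throughout this section we keep the hypotheses and notation of Theorem \ref{thm:conormal}. We write $e(R)$ for the multiplicity of $R$, and we put $d=\dim R$ and $r=\mu(I)=\rank F_0$. Note that $c\geq1$, since $R$ is singular. We will deduce Theorem \ref{thm:mult} from the following sharper inequality.

\begin{theorem}\label{thm:inequality}
If $m\geq6s+1$ for an integer $s\geq2$, then
\[
e(R)>\frac15\max\Big\{3,\ \frac cs\Big\}^s.
\]
\end{theorem}

We begin by showing that $R$ is far from being a complete intersection.

\begin{lemma}\label{lem:defect}
If $j\geq1$ and $3j<m$, then $r\geq c+j$ and $\rank F_1>j$.
\end{lemma}

\begin{proof}
Let $H=\coker(F_2\to F_1)$, so that $\mu(H)=\rank F_1$. Since $m>3$, Theorem \ref{thm:conormal}(\ref{acyclic}) gives $H_1(F)=0$. Hence
\[
0\to H\to F_0\to I/I^2\to0
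\]
is exact, and $H$ has rank $g:=r-c$.

We claim that $\bigwedge^qH$ is torsion-free for $1\leq q\leq j$. The cone $F'$ of the inclusion $F_0\to F$ is quasi-isomorphic to $F/F_0$, which lies in homological degrees $\geq1$. Therefore
\[
H_q(\Sym^qF')=\coker\Big(\textstyle\bigwedge^{q-1}F_1\otimes F_2\to\bigwedge^qF_1\Big)=\bigwedge^qH.
\]
On the other hand, the projection $F'\to F_0[1]$ induces a surjection $\Sym^qF'\to(\bigwedge^qF_0)[q]$. Its kernel is an iterated extension of the complexes
\[
\Sym^iF\otimes\big(\textstyle\bigwedge^{q-i}F_0\big)[q-i],\qquad1\leq i\leq q.
\]
The $i$-th complex has $H_q$ equal to $H_i(\Sym^iF)\otimes\bigwedge^{q-i}F_0$. This vanishes by Theorem \ref{thm:conormal}(\ref{acyclic}), because $3i<m$. Thus $\bigwedge^qH$ embeds in $\bigwedge^qF_0$, proving the claim.

If $H$ were free (possibly zero), then $I$ would be generated by a regular sequence, by Theorem \ref{thm:Briggs}. Some affine neighborhood of our singular point would then be lci and $K_2$-regular, contradicting Theorem \ref{thm:known}(\ref{lci}). So $H$ is not free, and hence $\mu(H)>g$. It follows that $\bigwedge^{g+1}H$ is a nonzero torsion module. By the claim, $g\geq j$, and so $\rank F_1=\mu(H)>j$.
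\end{proof}

Next we bound the size of $N_k$ in terms of the multiplicity. The field $\kappa$ is infinite, so we may choose a regular system of parameters $x_1,\dots,x_d,y_1,\dots,y_c$ of $A$ such that $\fq=(x_1,\dots,x_d)$ generates a reduction of the maximal ideal of $R$. For an $A$-module $N$, write $\overline N=N/\fq N$.

\begin{proposition}\label{prop:length}
If $k\geq0$ and $2k+2<m$, then
\[
\binom{r+k-1}{k}\leq e(R)\binom{c+k-1}{k}\qquad\text{and}\qquad\ell(\overline{N_k})\leq(c+1)\,e(R)\binom{c+k-1}{k}.
\]
\end{proposition}

\begin{proof}
Choose a coefficient field of the completion $\widehat A$, and let $A_0=\kappa[[x_1,\dots,x_d]]\subset\widehat A$. Then $\widehat R$ is finite over $A_0$, and
\[
\rho:=\rank_{A_0}\widehat{N_k}=e(\fq;N_k)=e(R)\binom{c+k-1}{k}.
\]

The homology of $\widehat{M_k}=M_k\otimes_A\widehat A$ is finite over $A_0$. So $\widehat{M_k}$ is represented in $D(A_0)$ by a bounded minimal complex $V$ of finite free $A_0$-modules. We claim that $V_i=0$ for $i>0$. Let $i$ be maximal with $V_i\neq0$. The Koszul complex of $x_1,\dots,x_d$ on $\widehat{M_k}$ has homology $V\otimes_{A_0}\kappa$. Its top homology is thus a nonzero $\widehat A$-module of finite length in degree $i$, and this module has a nonzero socle. Taking the Koszul complex of $y_1,\dots,y_c$ as well, we get $\Tor^A_{i+c}(M_k,\kappa)\neq0$. By Theorem \ref{thm:conormal}(\ref{factor}), $i\leq0$.

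Hence $V=[V_0\to V_{-1}\to\cdots]$, and $u_k$ is given by an $A_0$-linear map
\[
u\colon\widehat{N_k}\to H_0(V)\subset V_0.
\]
Since $V$ is a bounded complex of free modules, every morphism in $D(A_0)$ from $V$ to a module is given by a linear map out of $V_0$. By Theorem \ref{thm:conormal}(\ref{factor}), the maps $y_i\colon\widehat{N_k}\to\widehat{N_k}$ and $f\colon\widehat{N_k}\to\widehat{N_{k+1}}$, for $f\in I$, therefore factor through $u$ as maps of $A_0$-modules.

Elements of $V_0$ that are linearly independent in $V_0\otimes_{A_0}\kappa$ are linearly independent over $A_0$. So $u\otimes_{A_0}\kappa$ has rank at most $\rho$. It follows that each of the maps
\[
y_i\colon\overline{N_k}\to\overline{N_k},\qquad f\colon\overline{N_k}\to\overline{N_{k+1}}
\]
has image of length at most $\rho$.

Take $f\in I\setminus\fn I$. The ring $\bigoplus_jN_j/\fn N_j=\Sym_\kappa(I/\fn I)$ is a polynomial ring in $r$ variables, so multiplication by $f$ is injective on it. Hence
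\[
\binom{r+k-1}{k}=\ell(N_k/\fn N_k)\leq\rho.
\]
Moreover, $\fn\overline{N_k}=\sum_{i=1}^cy_i\overline{N_k}$ has length at most $c\rho$. Adding the two bounds gives $\ell(\overline{N_k})\leq(c+1)\rho$.
\end{proof}

The first inequality of Proposition \ref{prop:length} is effective in small codimension, and the second in large codimension.

\begin{proof}[Proof of Theorem \ref{thm:inequality}]
Put $n=3s$. Proposition \ref{prop:length} applies for $0\leq k\leq n-1$, and Lemma \ref{lem:defect} gives $r\geq c+2s$. In both cases below we use Jensen's inequality for the convex function $t\mapsto\log(1+a/t)$ on $(0,\infty)$, where $a>0$.

\medskip
\noindent\textbf{Case $c\leq3s$.} The first inequality of Proposition \ref{prop:length}, with $k=n-1$, gives
\[
e(R)\geq\prod_{i=0}^{n-2}\frac{r+i}{c+i}\geq\prod_{i=0}^{n-2}\Big(1+\frac{2s}{3s+i}\Big).
\]
The average of the denominators $3s+i$ is less than $9s/2$, and $(13/9)^3>3$. Hence
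\[
e(R)\geq\Big(\frac{13}9\Big)^{3s-1}>\frac9{13}\,3^s>\frac{3^s}5.
\]

\medskip
\noindent\textbf{Case $c>3s$.} The ring $\overline A$ is regular of dimension $c$. The module $\overline{N_k}$ surjects onto $I^k\overline A/I^{k+1}\overline A$, and $I^n\subset\fn^{2n}$. Therefore
\[
\binom{c+2n-1}{c}=\ell(\overline A/\fn^{2n}\overline A)\leq\sum_{k=0}^{n-1}\ell(\overline{N_k})\leq(c+1)\,e(R)\binom{c+n-1}{c}.
\]
Put $v=c/n>1$. The integers $n+1,\dots,2n-1$ have average $3n/2$, so
\[
e(R)\geq\frac1{c+1}\prod_{j=n}^{2n-1}\frac{c+j}{j}\geq\frac1n\prod_{j=n+1}^{2n-1}\Big(1+\frac cj\Big)\geq\frac1n\Big(1+\frac{2v}3\Big)^{n-1}.
\]
The weighted AM--GM inequality gives $1+2v/3\geq\frac53v^{2/5}$. Also $\frac25(n-1)\geq s$, because $s\geq2$. Thus
\[
e(R)\geq\frac1{3s}\Big(\frac53\Big)^{3s-1}v^s=\frac{(125/81)^s}{s}\cdot\frac{(3v)^s}{5}>\frac15\Big(\frac cs\Big)^s,
\]
where the last step uses $(125/81)^s>(3/2)^s>s$.
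\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
Suppose that $x$ is singular. Let $R$ be the local ring at the generic point of a component of $\Sing(X)$ through $x$. The ring $\cO_{X,x}$ is a domain by Theorem \ref{thm:known}(\ref{normal}), and $R$ is a localization of it. Hence $e(R)\leq e$ by semicontinuity of multiplicity \cite[Theorem 40.1]{Nagata}.

Let $s=\lfloor(m-1)/6\rfloor$. Then $s\geq2$ and
\[
s\geq\frac{m-6}6\geq\frac23\log_2e+\frac32.
\]
Since $3^{2/3}>2$ and $3^{3/2}>5$, we get $3^s>5e$. Theorem \ref{thm:inequality} now gives $e(R)>3^s/5>e$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:reduction}]
Suppose that $X$ is $K_{30t+1}$-regular. As $x$ is isolated in $\Sing(X)$, Theorem \ref{thm:inequality} applies to $R=\cO_{X,x}$ with $s=5t$. Writing $w=\max\{3,c/(5t)\}$, we obtain
\[
e(R)>\frac{w^{5t}}5\geq\Big(\frac{81w}5\Big)^t>(16w)^t.
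\]
On the other hand, $\fq$ is a minimal reduction of $\fm$, so $R/\fq$ has embedding dimension $c$. Since $\fm^{t+1}\subset\fq$ and $t!\geq(t/3)^t$, we have
\[
e(R)\leq\ell(R/\fq)\leq\binom{c+t}{t}\leq\Big(\frac{3c}t+3\Big)^t\leq(16w)^t.
\]
This is a contradiction.
\end{proof}

\section{$K$-regularity and embedding codimension: proof of Theorem \ref{thm:codim}}

Theorem \ref{thm:conormal}(\ref{factor}) implies that multiplication by $f\in I$ kills $\Tor^A_j(N_k,\kappa)$ for $j>c$. We prove Theorem \ref{thm:codim} by multiplying syzygies of $I$ together to produce classes that are not killed.

\begin{proposition}\label{prop:Tor}
In the setting of Theorem \ref{thm:conormal}, let $k\geq1$ and $3k+2<m$. Then for every $f\in I\setminus\fn I$, the map
\[
f\colon\Tor^A_k(N_k,\kappa)\longrightarrow\Tor^A_k(N_{k+1},\kappa)
\]
is nonzero.
\end{proposition}

\begin{proof}
Let $t_1,\dots,t_h$ be a regular system of parameters of $A$. Let $\Lambda$ be its Koszul algebra, with generators $T_i$ of degree one and $\partial T_i=t_i$. The homology of the dg algebra $\Lambda\otimes_A\Sym_RF$ is $\Tor^A(\Sym_RF,\kappa)$. The augmentation $\Lambda\to\kappa$ induces a map of dg algebras
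\[
\varepsilon\colon\Lambda\otimes_A\Sym_RF\longrightarrow\Sym_\kappa(F\otimes_R\kappa).
\]
The target has zero differential, because $F$ is minimal.

By Lemma \ref{lem:defect}, we may choose distinct elements $b_1,\dots,b_k$ of a basis of $F_1$. By minimality, $\partial b_j=\sum_it_iw_{ij}$ for some $w_{ij}\in F_0$. Then
\[
z_j=b_j-\sum_iT_iw_{ij}\in\Lambda\otimes_AF
\]
is a cycle of degree one with $\varepsilon(z_j)=b_j\otimes1$. So $z=z_1\cdots z_k$ is a cycle of degree $k$ in $\Lambda\otimes_A\Sym^kF$.

Let $w\in F_0$ lift the class of $f$ in $I/I^2$. Then $\varepsilon(wz)$ is the image of $w\otimes(b_1\wedge\cdots\wedge b_k)$ in $(F_0\otimes\kappa)\otimes\bigwedge^k(F_1\otimes\kappa)$, which is nonzero. Hence $wz$ is not a boundary, that is,
\[
0\neq[wz]\in\Tor^A_k(\Sym^{k+1}F,\kappa).
\]

Since $2(k+1)+k<m$, Theorem \ref{thm:conormal}(\ref{acyclic}) gives $H_i(\Sym^{k+1}F)=0$ for $1\leq i\leq k$. The fiber of $\Sym^{k+1}F\to N_{k+1}$ therefore has homology only in degrees $>k$, and so
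\[
\Tor^A_k(\Sym^{k+1}F,\kappa)\longrightarrow\Tor^A_k(N_{k+1},\kappa)
\]
is injective. As $\Sym F\to\bigoplus_jN_j$ is multiplicative, this map sends $[wz]$ to $f\zeta$, where $\zeta\in\Tor^A_k(N_k,\kappa)$ is the image of $[z]$. Thus $f\zeta\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:codim}]
Suppose that $x$ is singular. Let $R$ be the local ring at the generic point of a component of $\Sing(X)$ through $x$. The domain $\cO_{X,x}$ is the quotient of a regular local ring by a prime of height $c$, and hence so is its localization $R$. Thus, in a presentation $R=A/I$ with $I\subset\fn^2$, the height $c'$ of $I$ satisfies $1\leq c'\leq c$.

Take $m=3c+6$ and $k=c'+1$, so that $3k+2<m$. Choose $f\in I\setminus\fn I$. By Proposition \ref{prop:Tor}, the map $f\colon\Tor^A_k(N_k,\kappa)\to\Tor^A_k(N_{k+1},\kappa)$ is nonzero. By Theorem \ref{thm:conormal}(\ref{factor}), it factors through $\Tor^A_k(M_k,\kappa)$, which vanishes because $k>c'$. This contradiction shows that $X$ is smooth at $x$. The final equivalence follows, since smooth varieties are $K_m$-regular for all $m$.
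\end{proof}

\begin{thebibliography}{99}

\bibitem{BMS} B.~Bhatt, L.~Ma, and K.~Schwede, \emph{The dualizing complex of $F$-injective and Du Bois singularities}, Math. Z. \textbf{288} (2018); arXiv:1512.05374.

\bibitem{Briggs} B.~Briggs, \emph{Vasconcelos' conjecture on the conormal module}, Invent. Math. \textbf{227} (2022); arXiv:2006.04247.

\bibitem{CHWW} G.~Corti\~nas, C.~Haesemeyer, M.~E.~Walker, and C.~Weibel, \emph{Bass' $NK$ groups and cdh-fibrant Hochschild homology}, Invent. Math. \textbf{181} (2010).

\bibitem{CHW} G.~Corti\~nas, C.~Haesemeyer, and C.~Weibel, \emph{$K$-regularity, cdh-fibrant Hochschild homology, and a conjecture of Vorst}, J. Amer. Math. Soc. \textbf{21} (2008).

\bibitem{HH} C.~Haesemeyer and G.~Henderson-Walshe, \emph{$K_2$-regularity is equivalent to smoothness for toric varieties}, arXiv:2608.27761.

\bibitem{HW} C.~Haesemeyer and C.~Weibel, \emph{$K_2$-regularity and normality}, arXiv:2501.01567.

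\bibitem{KST} M.~Kerz, F.~Strunk, and G.~Tamme, \emph{Towards Vorst's conjecture in positive characteristic}, Compos. Math. \textbf{157} (2021).

\bibitem{KS} S.~Kov\'acs and K.~Schwede, \emph{Hodge theory meets the minimal model program: a survey of log canonical and Du Bois singularities}, arXiv:0909.0993.

\bibitem{MX} P.~Mantero and Y.~Xie, \emph{On the Cohen--Macaulayness of the conormal module of an ideal}, J. Algebra \textbf{372} (2012); arXiv:1103.5518.

\bibitem{MP} M.~Musta\c{t}\u{a} and M.~Popa, \emph{Hodge filtration on local cohomology, Du Bois complex, and local cohomological dimension}, Forum Math. Pi \textbf{10} (2022).

\bibitem{Nagata} M.~Nagata, \emph{Local rings}, Interscience, 1962.

\bibitem{PS} C.~Peters and J.~Steenbrink, \emph{Mixed Hodge structures}, Springer, 2008.

\bibitem{Quillen} D.~Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. \textbf{341}, Springer, 1973.

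\bibitem{Roberts} P.~Roberts, \emph{Cohen--Macaulay complexes and an analytic proof of the new intersection conjecture}, J. Algebra \textbf{66} (1980).

\bibitem{SS} M.~Satriano and W.~Shen, \emph{$K$-regularity for finite quotient singularities}, arXiv:2609.21043.

\bibitem{Shen} W.~Shen, \emph{On higher Du Bois singularities and $K$-regularity}, arXiv:2504.12402.

\bibitem{Steenbrink} J.~Steenbrink, \emph{Vanishing theorems on singular spaces}, Ast\'erisque \textbf{130} (1985).

\bibitem{Vorst} T.~Vorst, \emph{Localization of the $K$-theory of polynomial extensions}, Math. Ann. \textbf{244} (1979).

\end{thebibliography}

\end{document}
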